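\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\dist}{\mathrm{dist}}

\title{Local trace formulae on the\\ Heisenberg time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For chaotic systems, the semiclassical trace formula is known for times
logarithmic in Planck's constant $\hbar$, while single eigenvalues become
visible only at the much longer Heisenberg time. We prove that for
real-analytic data the formula holds up to times of order $1/\hbar$, with an
exponentially small error, both for the Toeplitz quantization of an Anosov
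symplectomorphism and for the Laplacian in variable negative curvature. On
surfaces this is a fixed fraction of the Heisenberg time. For the Laplacian,
and for nonlinear perturbations of cat maps, the series attached to each
periodic orbit is Borel summable, and the resummed formula is exact. If the
perturbation of the cat map is small, independently of $\hbar$, we go beyond
the Heisenberg time. Finite sums over periodic orbits then determine every
eigenvalue, and the local spectral density, far below the mean level spacing.
\end{abstract}

\section{Introduction}

This paper is about the range of times in which a trace formula is valid.

As Planck's constant $\hbar$ tends to zero, the trace of a quantum propagator
at time $t$ has an expansion indexed by the classical orbits of period $t$
\cite{gu}, \cite{dg}. In Toeplitz quantization, such expansions and the local
asymptotics behind them are found in \cite{z}, \cite{ch-lef}, \cite{p}; the
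local versions carry information on eigenfunctions as well as on eigenvalues.
In these theorems $t$ stays bounded. But times up to $T$ resolve the spectrum
only at scale $1/T$. To see the eigenvalues one by one, $T$ must reach the
\textit{Heisenberg time}, which is $2\pi$ divided by their mean spacing. For
maps of a surface, and for geodesic flows on a surface, it has order
$1/\hbar$. Periodic orbit theory in physics uses the trace formula on this
scale \cite{bk}, \cite{af}.

When the dynamics is chaotic, the sum of the absolute values of the orbit
contributions grows exponentially with $T$. A remainder $O(\hbar^N)$ for each
orbit is therefore useful only if $T=O(\log(1/\hbar))$. Longer times have been
accessible in homogeneous situations where the formula is an identity, such as
constant curvature \cite{se} and linear cat maps \cite{ke}. We shall show that
real-analyticity suffices to reach times of order $1/\hbar$.

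We begin with Toeplitz quantization, in the notation of \cite{p}. Let $M$ be a
connected complex projective manifold of dimension $\dd$, and $(B,h)$ a
positive line bundle on it, with $h$ real-analytic. Let $\pi:X\rightarrow M$ be
the unit circle bundle of $B^\vee$, with connection form $\alpha$. The volume
form $d\mu_X$ is the one that projects to the K\"ahler volume $dV_M$. We denote
by $\Pi_k$ the orthogonal projector onto the $k$-th isotype $H_k(X)$ of the
Hardy space, so that $\hbar=1/k$, and we set $T_k(g)=\Pi_k\,g\,\Pi_k$.

The squared norm on $B^\vee$ has a polarization $E(x,y)$, holomorphic in $x$
and antiholomorphic in $y$, defined when $\pi(x)$ is close to $\pi(y)$. On
$X\times X$ it satisfies $E(e^{i\theta}x,e^{i\theta'}y)=e^{i(\theta-\theta')}E(x,y)$
and
\begin{equation}
\label{eqn:E}
E(x,x)=1,\quad d_{(x,x)}E=i(\alpha_x,-\alpha_x),\quad
|E(x,y)|\le e^{-c\,\dist_M(\pi x,\pi y)^2}.
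\end{equation}

\begin{defn}
\label{defn:analytic}
A family $R_k=\Pi_kR_k\Pi_k$ is an \textit{analytic Toeplitz operator} if there
are $\delta_0,C_0>0$ and functions $\rho_l$ on
$\{\dist_M<\delta_0\}\subseteq M\times M$ with the following properties. The
$\rho_l$ extend holomorphically to a common complex neighborhood, where
$|\rho_l|\le C_0^{l+1}l!$. For every sufficiently small $\eta>0$ there is $c>0$
such that, uniformly on $X\times X$,
\begin{equation}
\label{eqn:kernel}
R_k(x,y)=\left(\frac k\pi\right)^{\dd}E(x,y)^k\sum_{l\le \eta k}
\rho_l(\pi x,\pi y)\,k^{-l}+O\left(e^{-ck}\right),
\end{equation}
the first term being read as zero if $\dist_M(\pi x,\pi y)\ge\delta_0$.
\end{defn}

By \cite{rsv}, \cite{de}, \cite{ch-an}, these operators form an algebra, which
contains $\Pi_k$ and $T_k(g)$ for every real-analytic $g$.

Let $\phi$ be a real-analytic symplectomorphism of $M$ that lifts to a
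diffeomorphism $\phi^X$ of $X$ preserving $\alpha$. As in \cite{z} and
\cite{p}, we quantize it by
$$
U_k=R_k\circ\left((\phi^X)^{-1}\right)^*\circ\Pi_k:H_k(X)\longrightarrow H_k(X),
$$
where $R_k$ is now an arbitrary analytic Toeplitz operator. In \cite{z} the
factor $R_k$ serves to make $U_k$ unitary, but we shall not need unitarity. The
\textit{action} $S_t(m)\in\R/2\pi\Z$ of a point $m\in\Fix(\phi^t)$ is defined by
$(\phi^X)^t(x)=e^{-iS_t(m)}x$ for $x\in\pi^{-1}(m)$.

\begin{thm}
\label{thm:toeplitz}
Suppose that $\phi$ is Anosov, and let $g$ be a real-analytic function on $M$.
For $t\ge1$ and $m\in\Fix(\phi^t)$, let $a_l(t,m)$ be the stationary phase
coefficients of the orbit of $m$, defined in (\ref{eqn:coefficients}); each
depends only on a finite jet of the data along the orbit. For every
sufficiently small $\eta>0$ there are $C>1$ and $c,k_0>0$ such that the
following holds.
\begin{enumerate}
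\item $|a_l(t,m)|\le C^{t+l}\,l!$ for all $l$, $t$ and $m$.
\item For all $k\ge k_0$ and all $t\ge1$,
\begin{equation}
\label{eqn:main}
\Bigg|\tr\left(T_k(g)\,U_k^t\right)-\sum_{m\in\Fix(\phi^t)}e^{ikS_t(m)}
\sum_{l\le\eta k}a_l(t,m)\,k^{-l}\Bigg|\le C^t\,e^{-ck}.
\end{equation}
In particular, the error is at most $e^{-ck/2}$ for $t\le ck/(2\log C)$.
\end{enumerate}
\end{thm}

For fixed $t$ this is the usual expansion; if $U_k$ is unitary, then
$|a_0(t,m)|=|g(m)|\,|\det(I-d_m\phi^t)|^{-1/2}$ \cite{z}, \cite{ch-lef}. When
$\dd=1$, the range of times in (\ref{eqn:main}) is a fixed fraction of the
Heisenberg time $\dim H_k(X)$.

To pass the Heisenberg time we turn to perturbed cat maps \cite{bok}, the
standard model of nonlinear quantum chaos. Fix an integer $\nu\ge3$ and a
number $Y>0$. Let $V$ be a real $1$-periodic function which extends
holomorphically to a strip, with
\begin{equation}
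\label{eqn:V}
|V''(q)|\le\frac{\nu-2}{2}\qquad\mbox{for }|\Im q|<Y.
\end{equation}
However large $Y$ is, every small enough multiple of a real trigonometric
polynomial satisfies (\ref{eqn:V}). The map
$\phi(q,p)=\big(\nu q+V'(q)-p,\,q\big)$ of $\R^2/\Z^2$ is Anosov. For $\nu k$
even, its quantization is the unitary matrix
\begin{equation}
\label{eqn:cat}
U_k(j',j)=(ik)^{-1/2}\,e^{2\pi ik\left(\nu q^2/2+V(q)-qq'\right)},\qquad
q=\frac jk,\quad q'=\frac{j'}k,
\end{equation}
with $j,j'\in\Z/k\Z$. The Heisenberg time is $k$. A $1$-periodic function $g$
acts as the diagonal matrix with entries $g(j/k)$. We assume that $g$ is
holomorphic for $|\Im q|<Y$, with finite supremum $\|g\|_Y$ there.

Each $m\in\Fix(\phi^t)$ has an action $S_t(m)$ and stationary phase
coefficients $a_l(t,m;g)$, defined in \S\ref{sct:cat}. These depend on finitely
many derivatives of $V$ and $g$ along the orbit. Let us set
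$\Lambda=(\nu-2)Y^2/128$ and
$$
\mathcal{G}_t(g)=\sum_{m\in\Fix(\phi^t)}e^{ikS_t(m)}\sum_{l\le\Lambda k}a_l(t,m;g)\,k^{-l}.
$$
For $n\in\Z/k\Z$, the function $g_n(q)=k^{-1}\sum_{j=0}^{k-1}e^{2\pi ij(q-n/k)}$
acts as the projector on the $n$-th coordinate. Let $\widetilde P$ and
$\widetilde Q_n$ be the Taylor polynomials, of degrees $k$ and $k-1$
respectively, of
$$
\exp\Big(-\sum_{t=1}^k\mathcal{G}_t(1)\,\frac{z^t}{t}\Big)
\qquad\mbox{and}\qquad
\widetilde P(z)\sum_{t=1}^k\mathcal{G}_t(g_n)\,z^{t-1}.
$$
Both are built from finitely many terms attached to the real orbits of period
at most $k$. Finally, let $e_1,\ldots,e_k$ be an orthonormal basis with
$U_ke_j=\zeta_j^{-1}e_j$.

\begin{thm}
\label{thm:cat}
Assume (\ref{eqn:V}), and let $U_k$ be given by (\ref{eqn:cat}).
\begin{enumerate}
\item The series
$\mathcal{B}_{t,m}(\sigma)=\sum_la_l(t,m;g)\,(-i\sigma)^l/\Gamma(t/2+l)$
converges near $0$ and continues analytically along $[0,+\infty)$. For all $t$
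and $k$,
$$
\tr\left(g\,U_k^t\right)=\sum_{m\in\Fix(\phi^t)}e^{ikS_t(m)}
\left(\frac ki\right)^{t/2}\lim_{\epsilon\downarrow0}\int_0^{\infty}
e^{(ik-\epsilon)\sigma}\sigma^{t/2-1}\,\mathcal{B}_{t,m}(\sigma)\,d\sigma.
$$
\item There is $C$, depending only on $\nu$, such that for $1\le t\le\Lambda k$
$$
\left|\tr\left(g\,U_k^t\right)-\mathcal{G}_t(g)\right|\le C^t\,\|g\|_Y\,e^{-\Lambda k}.
$$
\item For every $D>0$ there is $Y_0=Y_0(\nu,D)$ such that the following holds
if $Y\ge Y_0$ and $k$ is large. The polynomial $\widetilde P$ has $k$ zeros,
which can be numbered so that
$$
|\widetilde\zeta_j-\zeta_j|\le k^{-D},\qquad j=1,\ldots,k.
$$
Moreover, for every $n$ and every circle $\mathcal{C}\subseteq\{|z|\le2\}$ at
distance at least $k^{-D}$ from all the $\zeta_j$,
$$
\sum_{\zeta_j\ \mathrm{inside}\ \mathcal{C}}|e_j(n)|^2=
-\frac1{2\pi i}\oint_{\mathcal{C}}\frac{\widetilde Q_n(z)}{\widetilde P(z)}\,dz
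+O\left(e^{-k}\right).
$$
\end{enumerate}
\end{thm}

The mean spacing is $2\pi/k$. Thus statement 3 is a quantization rule for all
the levels of a nonlinear chaotic system, with a nonlinearity that does not
shrink with $\hbar$. It also recovers the intensity of each eigenfunction whose
eigenvalue is at distance at least $2k^{-D}$ from the others.

Our last theorem concerns flows, in the Riemannian setting. Let $N$ be a closed
real-analytic Riemannian manifold of dimension $n\ge2$ and negative sectional
curvature, with Laplacian $\Delta\ge0$ and eigenvalues $\lambda_j^2$. Let
$K(t,x,y)$ be the kernel of $\sin(t\sqrt\Delta)/\sqrt\Delta$ on the universal
cover $\widetilde N$. As distributions on $t>0$,
\begin{equation}
\label{eqn:classes}
\sum_j\frac{\sin(t\lambda_j)}{\lambda_j}=\sum_{[\gamma]}w_\gamma(t),\qquad
w_\gamma(t)=\int_{Z_\gamma\backslash\widetilde N}K(t,x,\gamma x)\,dx,
\end{equation}
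where $[\gamma]$ runs over the conjugacy classes of $\pi_1(N)$ and $Z_\gamma$
is the centralizer of $\gamma$. Each class $[\gamma]\neq[1]$ contains one
closed geodesic, of length $\ell_\gamma$. The \textit{wave invariants} of this
geodesic are the coefficients of the singularity of $w_\gamma$ at
$\ell_\gamma$; they depend only on jets of the metric along it \cite{dg},
\cite{do}.

\begin{thm}
\label{thm:flow}
There are $\delta,\eta,C>0$, depending only on $N$, such that the following
holds.
\begin{enumerate}
\item For every $\gamma\ne1$ we have
$w_\gamma=\mathbf{1}_{[\ell_\gamma,+\infty)}\,W_\gamma$, where $W_\gamma$ is
holomorphic in the complex $\delta$-neighborhood of $[\ell_\gamma,+\infty)$ and
$|W_\gamma(t)|\le Ce^{C|t|}$ there. The function $w_1$ is analytic on
$(0,+\infty)$, and is holomorphic with the same bound in the
$\delta$-neighborhood of $[1,+\infty)$.
\item Let $\lambda\ge1/\eta$, $L=\lfloor\eta\lambda\rfloor$ and $T>1$. If
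$\chi\in\mathcal{C}^\infty_0\big((1,T)\big)$ satisfies $|\chi^{(l)}|\le L^l$
for $0\le l\le L$, then
\begin{eqnarray*}
\lefteqn{\tr\int\chi(t)\,e^{-i\lambda t}\,\frac{\sin(t\sqrt\Delta)}{\sqrt\Delta}\,dt}\\
&=&\sum_{[\gamma]\neq[1]}e^{-i\lambda\ell_\gamma}\sum_{l<L}
\frac{(\chi W_\gamma)^{(l)}(\ell_\gamma)}{(i\lambda)^{l+1}}
+O\left(e^{CT-\eta\lambda}\right),
\end{eqnarray*}
uniformly in $\lambda$, $T$ and $\chi$.
\end{enumerate}
\end{thm}

The Taylor coefficients of $W_\gamma$ at $\ell_\gamma$ are the wave invariants.
Statement 1 therefore says that the semiclassical series of each closed
geodesic is Borel summable, and that its sum is the exact contribution of
$[\gamma]$. This makes (\ref{eqn:classes}) a Selberg trace formula in variable
curvature. In statement 2 the error is exponentially small for
$T\le\eta\lambda/(2C)$, while on a surface the Heisenberg time is
$\mathrm{area}(N)\,\lambda$. The condition on $\chi$ only asks for smoothing at
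unit scale: it holds for any smooth function bounded by $1$, after $L$
convolutions with the uniform density on $[-1/L,1/L]$.

The closest earlier result is due to Faure \cite{fa}, who proved the trace
formula for smooth Anosov maps of the two-torus up to any constant multiple of
$\log(1/\hbar)$. In negative curvature, logarithmic times were reached in
\cite{be} and \cite{jpt}; see \cite{mo1}, \cite{mo2} for recent work on Anosov
energy levels. Faure and Tsujii \cite{ft} have a formula for all large times,
but for a different operator, constructed from the resonances of the classical
dynamics. To our knowledge, times that are a power of $1/\hbar$ had not been
reached for the operators considered here.

Several of our ingredients are borrowed. The localization of a long trace on
periodic orbits is the strategy of \cite{fa}. The Poisson summation in
\S\ref{sct:cat} is that of \cite{ke} and \cite{bok}, and the polynomials
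$\widetilde P$ and $\widetilde Q_n$ follow proposals in \cite{bk} and
\cite{af}. The use of Borel summation goes back to \cite{bb} and \cite{vo}, and
Cauchy estimates on nested domains are standard in analytic microlocal analysis
\cite{sj}. What we add is uniformity in the length of the orbit. For maps it
comes from a stationary phase estimate in a number of variables proportional to
$k$. For flows it comes from the contraction of backward rays, which compensates
for one of the two derivatives lost at each step of the transport equations.

Finally, we note what is not proved. General Hamiltonian flows in Toeplitz
quantization are not covered. In higher dimension $1/\hbar$ is below the
Heisenberg scale, and we obtain individual eigenvalues from finite sums only in
the setting of Theorem \ref{thm:cat}.

\section{Preliminaries and Notation}

We write $C$ and $c$ for positive constants that may change from line to line;
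they never depend on $k$, on the time, or on the orbit. In any dimension,
$|\cdot|$ is the Euclidean or Hermitian norm.

The following estimate replaces the stationary phase Lemma. The dimension enters
it only through an exponential factor.

\begin{lem}
\label{lem:laplace}
Let $k,\delta,b,A>0$. Suppose that $G(s,w)=\sum_jG_j(w)s^j$ is measurable in
$w\in\R^n$, is holomorphic for $|s|<\min(2k^{-1/2},\delta/|w|)$, and is bounded
there by $Ae^{-b|w|^2}$. Let $1\le L\le b\delta^2k/2$ be an integer. Then
$k^{-j/2}\int|G_j|\le A(2\pi/b)^{n/2}$ for $j<L$, and
\begin{eqnarray*}
\lefteqn{\Bigg|\int_{|w|<\delta\sqrt k/2}G\left(k^{-1/2},w\right)dw
-\sum_{j<L}k^{-j/2}\int_{\R^n}G_j(w)\,dw\Bigg|}\\
&\le&A\,(4\pi/b)^{n/2}\left(2^{1-L}+L\,e^{-b\delta^2k/16}\right).\qquad\qquad\qquad
\end{eqnarray*}
\end{lem}

\begin{proof}
If $|w|<\delta\sqrt k/2$, Cauchy's inequalities give
$k^{-j/2}|G_j(w)|\le 2^{-j}Ae^{-b|w|^2}$. Summing over $j\ge L$ and integrating
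gives the first error term. Otherwise set $x=|w|/(\delta\sqrt k)$. Since
$x\le e^{x^2}$, for $j<L$ we have
$$
k^{-j/2}|G_j(w)|\le Ae^{-b|w|^2}x^j\le Ae^{-b|w|^2+Lx^2}\le Ae^{-b|w|^2/2}.
$$
The integral of $e^{-b|w|^2/2}$ over this region is at most
$e^{-b\delta^2k/16}(4\pi/b)^{n/2}$. Both claims follow.
\end{proof}

Next let $\phi$ be an Anosov diffeomorphism of $M$. An
\textit{$\epsilon$-pseudo-orbit} of period $t$ is a sequence
$(m_j)_{j\in\Z/t\Z}$ with $\dist_M\big(m_{j+1},\phi(m_j)\big)<\epsilon$ for all
$j$.

\begin{lem}
\label{lem:shadow}
There is $C_1\ge1$ such that the following holds for every sufficiently small
$\epsilon>0$ and every $t\ge1$.
\begin{enumerate}
\item Each $\epsilon$-pseudo-orbit of period $t$ stays within $C_1\epsilon$ of
the orbit of exactly one $m\in\Fix(\phi^t)$. There are at most $C^t$ such
points.
\item If $m\in\Fix(\phi^t)$ and $m_j=\exp_{\phi^j(m)}(z_j)$ with
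$\max_j|z_j|\le C_1\epsilon$, then
$$
\sum_{j\in\Z/t\Z}\dist_M\big(m_{j+1},\phi(m_j)\big)^2\ge c\sum_j|z_j|^2.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Statement 1 is the Anosov closing lemma together with expansivity (\S6.4 of
\cite{kh}). In exponential coordinates, $\phi$ reads
$z_j\mapsto A_jz_j+O(|z_j|^2)$. The periodic system $z_{j+1}-A_jz_j=y_j$ is
solved by propagating the stable components of $y$ forward and the unstable ones
backward. The resulting series give
$|z_j|\le C\sum_{i\in\Z}e^{-c|i|}|y_{j+i}|$, whence $|z|\le C|y|$ by Young's
inequality. The quadratic terms have norm $O(\epsilon|z|)$, and are absorbed for
small $\epsilon$.
\end{proof}

Lastly, let $\chi_+^a(s)=s_+^a/\Gamma(a+1)$, continued analytically to all $a$.
Thus $(\chi_+^a)'=\chi_+^{a-1}$ and $\chi_+^a*\chi_+^b=\chi_+^{a+b+1}$. Let
$r=r(x,y)$ be the distance on $\widetilde N$, and set $p=(n-1)/2$. Hadamard's
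convergence theorem for analytic metrics (\cite{ha}; Chapter 4 of \cite{fr})
states that, when $t>0$ and $r$ are small enough,
\begin{equation}
\label{eqn:hadamard}
K(t,x,y)=\sum_{j\ge0}v_j(x,y)\,\chi_+^{j-p}\left(t^2-r^2\right),
\qquad|v_j|\le C^{j+1}j!.
\end{equation}
Here the $v_j$ are holomorphic, and satisfy this bound, on a fixed complex
neighborhood of the diagonal.

\section{Proof of Theorem \ref{thm:toeplitz}}

The pull-back by $(\phi^X)^{-1}$ is unitary on $L^2(X)$, and
$R_k=\Pi_kR_k\Pi_k$. Hence
\begin{equation}
\label{eqn:path}
\tr\left(T_k(g)U_k^t\right)=\int_{X^t}\prod_{j\in\Z/t\Z}
R_k^{(j)}\big(x_{j+1},\phi^X(x_j)\big)\,d\mu_X(x_0)\cdots d\mu_X(x_{t-1}),
\end{equation}
where $R^{(t-1)}_k=T_k(g)R_k$ and the other factors equal $R_k$. All of them are
analytic Toeplitz operators. The integrand is invariant under the circle action
in each variable, so it descends to $M^t$.

Fix $\epsilon<\delta_0$ as in Lemma \ref{lem:shadow}. Let us replace each kernel
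in (\ref{eqn:path}) by the first term of (\ref{eqn:kernel}), multiplied by the
characteristic function of $\{\dist_M<\epsilon\}$. By (\ref{eqn:E}), this changes
the kernel by $O(e^{-ck})$ pointwise. Moreover, the absolute value of either
version has bounded integral in each variable. We make the replacements one at a
time. At each step we bound the difference pointwise, and integrate the remaining
open chain of $t-1$ factors successively. The total error is at most
$C^te^{-ck}$.

The domain of integration is now the set of $\epsilon$-pseudo-orbits. By Lemma
\ref{lem:shadow}, it is the disjoint union of at most $C^t$ sets
$\mathcal{P}_m$, indexed by $m\in\Fix(\phi^t)$. It suffices to evaluate the
integral $I_m$ over $\mathcal{P}_m$ with error $C^te^{-ck}$.

Choose $x\in\pi^{-1}(m)$. For $0\le j<t$, identify $T_{\phi^j(m)}M$ isometrically
with $\R^{2\dd}$. For small $z_j\in\R^{2\dd}$, let $\xi_j(z_j)\in X$ be the
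endpoint of the horizontal lift, starting at $(\phi^X)^j(x)$, of the geodesic
with initial velocity $z_j$. These charts belong to a real-analytic family with
compact parameter space. Hence the functions below extend holomorphically to a
fixed ball in each $z_j$, with uniform bounds. With $z=(z_j)\in\R^{2\dd t}$,
$$
I_m=\left(\frac k\pi\right)^{\dd t}e^{ikS_t(m)}\int_{\mathcal{P}_m}
e^{k\Phi(z)}\,\mathcal{A}\left(z;k^{-1/2}\right)dz.
$$
Here $\Phi=\sum_j\Psi_j(z_{j+1},z_j)$, where $\Psi_j$ is the branch vanishing at
the origin of
$$
\log\frac{E\big(\xi_{j+1}(z_{j+1}),\phi^X(\xi_j(z_j))\big)}
{E\big(\xi_{j+1}(0),\phi^X(\xi_j(0))\big)}.
$$
The amplitude $\mathcal{A}(z;s)$ is the product of the $t$ volume densities and
of the $t$ truncated symbols $\sum_{l\le\eta k}\rho_l^{(j)}s^{2l}$. If
$\eta\le1/(8C_0)$ and $|s|\le2k^{-1/2}$, the $l$-th term of each symbol is at
most $C_02^{-l}$. Thus $|\mathcal{A}|\le C^t$, also for small complex $z_j$.

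The charts are horizontal at the origin, and $\phi^X$ preserves $\alpha$. By
(\ref{eqn:E}), therefore, $d\Psi_j(0,0)=0$. It follows that $\Phi=\Phi_2+\Theta$,
where $\Phi_2$ is a quadratic form and
\begin{equation}
\label{eqn:cubic}
|\Theta(z)|\le C\sum_j|z_j|^3\le C|z|^3
\end{equation}
for complex $z$ of small norm. On the other hand, (\ref{eqn:E}) and statement 2
of Lemma \ref{lem:shadow} provide $b>0$, independent of $t$ and $m$, such that
$$
\Re\Phi(z)\le-2b|z|^2\qquad(z\in\mathcal{P}_m).
$$
Letting $z\rightarrow0$, we get $\Re\Phi_2(z)\le-2b|z|^2$ for all real $z$.

Choose $\delta>0$, independent of $t$, $m$ and $\eta$, so small that the real
ball $|z|<\delta$ lies in $\mathcal{P}_m$, and that $|\Theta(z)|\le b|z|^2$ on
the complex ball of the same radius. The region $|z|\ge\delta/2$ contributes to
$I_m$ at most
$$
C^t\,k^{\dd t}\int_{|z|\ge\delta/2}e^{-2bk|z|^2}\,dz\le C^t\,e^{-b\delta^2k/4}.
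$$
In the remaining ball we put $z=w/\sqrt k$, and define
$$
G(s,w)=\pi^{-\dd t}\exp\left(\Phi_2(w)+s^{-2}\,\Theta(sw)\right)\mathcal{A}(sw;s).
$$
By (\ref{eqn:cubic}), $G$ is holomorphic for $|s|<\min(2k^{-1/2},\delta/|w|)$. It
is bounded there by $C^te^{-b|w|^2}$. If $\eta<b\delta^2/6$ and $k$ is large,
Lemma \ref{lem:laplace} applies with $n=2\dd t$ and $L=2\lfloor\eta k\rfloor+1$,
and its error is at most $C^te^{-ck}$.

Since $G(-s,-w)=G(s,w)$, the odd coefficients $G_j$ integrate to zero. For
$l\le\eta k$ the coefficient $G_{2l}$ is unaffected by the truncation of the
symbols. Hence
\begin{equation}
\label{eqn:coefficients}
a_l(t,m)=\int_{\R^{2\dd t}}G_{2l}(w)\,dw
\end{equation}
is independent of $k$. It is the $l$-th coefficient in the ordinary stationary
phase expansion of $I_m$, and involves only finitely many derivatives of $\Phi$
and of the symbols at $z=0$. This proves statement 2.

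The first claim of Lemma \ref{lem:laplace} gives $|a_l(t,m)|\le C^tk^l$ whenever
$k\ge\max(k_0,l/\eta)$. Taking the least such $k$ proves statement 1.

\section{Proof of Theorem \ref{thm:cat}}
\label{sct:cat}

In this section the constants $C$ depend only on $\nu$. For
$q=(q_j)_{j\in\Z/t\Z}\in\R^t$ and $\mu\in\Z^t$, set
$$
\mathcal{S}_\mu(q)=\sum_j\left(\frac\nu2\,q_j^2-q_jq_{j+1}+V(q_j)-\mu_jq_j\right)
=\frac12\,q\cdot Hq+\sum_jV(q_j)-\mu\cdot q.
$$
The matrix $H$ is symmetric and integral, and $\nu-2\le H\le\nu+2$. By
(\ref{eqn:V}), $\mathcal{S}_\mu$ is uniformly convex, so it has exactly one
critical point $q^*$. The critical equations
$q_{j+1}+q_{j-1}=\nu q_j+V'(q_j)-\mu_j$ say that $m=(q_1^*,q_0^*)$ belongs to
$\Fix(\phi^t)$. Translating $q^*$ by $n\in\Z^t$ changes $\mu$ by $Hn$. Hence
$\Fix(\phi^t)$ is in bijection with $\Z^t/H\Z^t$, and has at most $(\nu+2)^t$
elements. We set $S_t(m)=2\pi\mathcal{S}_\mu(q^*)$.

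Choose $\beta\in\mathcal{C}^\infty_0(\R^t)$ with $\sum_{n\in\Z^t}\beta(q+n)=1$.
By (\ref{eqn:cat}) and Poisson summation,
\begin{eqnarray*}
\tr\left(gU_k^t\right)&=&(ik)^{-t/2}\sum_{q\in k^{-1}\Z^t}\beta(q)\,g(q_1)\,
e^{2\pi ik\mathcal{S}_0(q)}\\
&=&\left(\frac ki\right)^{t/2}\sum_{\mu\in\Z^t}\int\beta(q)\,g(q_1)\,
e^{2\pi ik\mathcal{S}_\mu(q)}\,dq.
\end{eqnarray*}
Since $\nu k$ is even,
$\mathcal{S}_{\mu+Hn}(q)-\mathcal{S}_\mu(q-n)\in k^{-1}\Z$. The terms in one
class modulo $H\Z^t$ therefore assemble into an integral over $\R^t$:
\begin{eqnarray}
\label{eqn:poisson}
\tr\left(gU_k^t\right)&=&\sum_{m\in\Fix(\phi^t)}e^{ikS_t(m)}I_m,\\
I_m&=&\left(\frac ki\right)^{t/2}\lim_{\epsilon\downarrow0}\int_{\R^t}g(q_1)\,
e^{2\pi(ik-\epsilon)(\mathcal{S}_\mu(q)-\mathcal{S}_\mu(q^*))}\,dq.\nonumber
\end{eqnarray}
To justify the limit, insert the partition of unity $\beta(q+n)$. The gradient of
$\mathcal{S}_\mu$ grows linearly and its higher derivatives are bounded. So, by
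integration by parts, the $n$-th piece is $O(|n|^{-\infty})$ uniformly for
$0\le\epsilon\le1$. We define $\sum_la_l(t,m;g)k^{-l}$ to be the stationary phase
expansion of $I_m$ for fixed $t$ and $g$.

We now pass to polar coordinates about $q^*$. For a unit vector
$\omega\in\R^t$, let
$\psi_\omega(r)=\mathcal{S}_\mu(q^*+r\omega)-\mathcal{S}_\mu(q^*)$.

\begin{lem}
\label{lem:morse}
The equation $\psi_\omega(r)=u^2/2$ has a solution $r=r_\omega(u)$, increasing
for real $u$, which is holomorphic for $|\Im u|<\sqrt{8\Lambda}$. On this strip
$|\Im r_\omega|<Y$ and $|r_\omega'|\le4$.
\end{lem}

\begin{proof}
Let $h=\omega\cdot H\omega\ge\nu-2$. For $|\Im r|<Y$ we have
$$
|\psi_\omega''(r)-h|=\Big|\sum_j\omega_j^2\,V''(q_j^*+r\omega_j)\Big|\le h/2.
$$
Hence $\psi_\omega'=hr(1+\epsilon_1)$ and $\psi_\omega=hr^2(1+\epsilon_2)/2$,
with $|\epsilon_1|,|\epsilon_2|\le1/2$. The function
$u(r)=r\sqrt{h(1+\epsilon_2)}$ has derivative
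$\sqrt h\,(1+\epsilon_1)/\sqrt{1+\epsilon_2}$. This has argument in
$[-\pi/4,\pi/4]$ and modulus at least $\sqrt{h/6}$, so that
$\Re u'\ge\sqrt h/4$.

It follows that $u$ is injective on the strip, that $|u|\ge|r|/4$, and that
$|\Im u|\ge\sqrt h\,|\Im r|/4$. Thus the image of $u$ meets the strip
$|\Im u|<\sqrt{\nu-2}\,Y/4=\sqrt{8\Lambda}$ in a nonempty, open and relatively
closed set. So it contains that strip, and we take $r_\omega=u^{-1}$.
\end{proof}

Let us set
$$
J_\omega(u)=g\big(q_1^*+r_\omega(u)\,\omega_1\big)
\left(\frac{r_\omega(u)}u\right)^{t-1}r_\omega'(u).
$$
On the strip of Lemma \ref{lem:morse} this is holomorphic and bounded by
$4^t\|g\|_Y$. Also $J_{-\omega}(u)=J_\omega(-u)$, so that
$J(u)=\int_{S^{t-1}}J_\omega(u)\,d\omega$ is even. We have
\begin{equation}
\label{eqn:radial}
I_m=\left(\frac ki\right)^{t/2}\lim_{\epsilon\downarrow0}\int_0^\infty
e^{\pi(ik-\epsilon)u^2}u^{t-1}J(u)\,du.
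\end{equation}
Put $\sigma=\pi u^2$. Then $u^{t-1}J(u)\,du=\sigma^{t/2-1}\mathcal{B}(\sigma)\,d\sigma$,
where $\mathcal{B}$ is analytic near $[0,+\infty)$. In the expansion of
(\ref{eqn:radial}), the monomial $\sigma^l$ contributes $\Gamma(t/2+l)(-ik)^{-l}$.
Hence $\mathcal{B}=\mathcal{B}_{t,m}$, and statement 1 follows from
(\ref{eqn:poisson}).

For statement 2, let $y=\sqrt\Lambda$. We deform the contour in
(\ref{eqn:radial}) to the segment from $0$ to $(1+i)y$, followed by the half-line
$u=x+iy$, $x\ge y$. On this contour $\Re(u^2)\ge0$ and the integrand with
$\epsilon=0$ is integrable, so we may set $\epsilon=0$.

On the half-line $|u|\le2x$ and
$|e^{\pi iku^2}|\le e^{-\pi\Lambda k}e^{-\pi kxy}$. Since
$\mathrm{vol}(S^{t-1})\,(t-1)!\le C^tt^{t/2}$, its contribution is at most
$$
C^t\|g\|_Y\,\mathrm{vol}(S^{t-1})\,k^{t/2}\,\frac{(t-1)!}{(\pi ky)^t}\,e^{-\pi\Lambda k}
\le C^t\|g\|_Y\left(\frac t{\Lambda k}\right)^{t/2}e^{-\pi\Lambda k}.
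$$
This is admissible for $t\le\Lambda k$. The segment contributes
$$
\int_{|w|<\sqrt{2\Lambda k}}G\left(k^{-1/2},w\right)dw,\qquad
G(s,w)=e^{-\pi|w|^2}J_{w/|w|}\left(e^{i\pi/4}s|w|\right),
$$
with $w\in\R^t$. We apply Lemma \ref{lem:laplace} with $b=\pi$,
$\delta^2=8\Lambda$, $A=4^t\|g\|_Y$ and $L=2\lfloor\Lambda k\rfloor+1\le3\Lambda k$.
The odd terms vanish, and the even ones are $a_l(t,m;g)k^{-l}$ for
$l\le\Lambda k$. The error is at most
$$
8^t\|g\|_Y\left(2^{1-L}+Le^{-\pi\Lambda k/2}\right)\le C^t\|g\|_Y\,e^{-\Lambda k}.
$$
Summing over $m$ proves statement 2. Estimating the two pieces of the contour in
absolute value, we also obtain
\begin{equation}
\label{eqn:apriori}
\left|\tr\left(U_k^t\right)\right|\le C^t\qquad(1\le t\le\Lambda k).
\end{equation}

Let us now consider statement 3, assuming $\Lambda\ge1$. Define
$$
P(z)=\det(I-zU_k)=\exp\Big(-\sum_{t\ge1}\tr\left(U_k^t\right)\frac{z^t}t\Big),
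\qquad Q_n(z)=P(z)\sum_{t\ge1}U_k^t(n,n)\,z^{t-1}.
$$
Then
\begin{equation}
\label{eqn:residues}
\frac{Q_n(z)}{P(z)}=\sum_j\frac{|e_j(n)|^2}{\zeta_j-z},
\end{equation}
so $Q_n$ is a polynomial of degree at most $k-1$. We need a lower bound for $P$
that allows for clusters of eigenvalues.

\begin{lem}
\label{lem:lower}
If $k$ is large and $|z-\zeta_j|\ge k^{-D-2}$ for all $j$, then
$|P(z)|\ge e^{-C(D+1)k}$.
\end{lem}

\begin{proof}
Let $T=\lfloor c\log k\rfloor$, with $c$ small. The Fej\'er kernel of order $T$
is nonnegative, and at least $cT$ on $[-1/T,1/T]$. By (\ref{eqn:apriori}), its sum
over the eigenvalues, centered anywhere, is at most $k+2TC^T\le3k$. Hence every
arc of length $2/T$ contains at most $Ck/T$ of the $\zeta_j$. The number $N(r)$ of
the $\zeta_j$ within distance $r$ of $z$ is then at most $Ck(r+1/\log k)$, and
$$
\log|P(z)|=\sum_j\log|z-\zeta_j|\ge-\int_{k^{-D-2}}^1N(r)\,\frac{dr}r\ge-C(D+1)k.
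$$
\end{proof}

Fix a large number $A$. We have $\|g_n\|_Y\le e^{2\pi Yk}$, while $\Lambda$ is
quadratic in $Y$. By statement 2, if $Y\ge Y_0(\nu,A)$ then for all $t\le k$
$$
\left|\m{}\mathcal{G}_t(1)-\tr\left(U_k^t\right)\right|\le e^{-Ak},\qquad
\left|\mathcal{G}_t(g_n)-U_k^t(n,n)\right|\le e^{-Ak}.
$$
On power series modulo $z^{k+1}$, the $\ell^1$ norm of the coefficients is
submultiplicative. We have $\|P\|_1\le2^k$ and $|U_k^t(n,n)|\le1$. Modulo
$z^{k+1}$ we also have $\widetilde P=P\,e^F$, with $\|F\|_1\le ke^{-Ak}$. For
large $k$ it follows that
$$
\|\widetilde P-P\|_1+\|\widetilde Q_n-Q_n\|_1\le3^ke^{-Ak}.
$$
Thus for $|z|\le2$ both differences are at most $6^ke^{-Ak}$, and $|Q_n|\le5^k$.

Take $A$ large in terms of $\nu$ and $D$. By Lemma \ref{lem:lower} and Rouch\'e's
theorem, $P$ and $\widetilde P$ have the same number of zeros in each component of
the union of the discs $|z-\zeta_j|\le k^{-D-2}$. Each component has diameter at
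most $2k^{-D-1}$, and $\deg\widetilde P\le k$. This gives the claim on the zeros.
The same bounds give $|\widetilde Q_n/\widetilde P-Q_n/P|\le e^{-k}$ on
$\mathcal{C}$, and the last claim follows from (\ref{eqn:residues}).

\section{Proof of Theorem \ref{thm:flow}}

Let $-\kappa^2<0$ be an upper bound for the curvature. Since $N$ is compact, the
metric of $\widetilde N$ extends holomorphically, with uniform bounds, to a
complex ball of fixed radius in normal coordinates about any point. The same holds
on a complex tube of fixed width in Fermi coordinates $(\tau,w)$ along any
geodesic. Below, \lq ball\rq\ means complex ball.

Fix a small $r_0>0$, less than the length of every closed geodesic. In
(\ref{eqn:hadamard}) we write $t^2-r^2=(t-r)\big(2r+(t-r)\big)$, expand
binomially, and use $s^i\chi_+^a=(a+1)\cdots(a+i)\chi_+^{a+i}$. For
$r_0/2\le r\le2r_0$ and $t-r$ small, this gives
\begin{equation}
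\label{eqn:cone}
K(t,x,y)=\sum_{j\ge0}u_j(x,y)\,\chi_+^{j-p}(t-r),
\end{equation}
where $|u_j|\le C^{j+1}j!$ on a complex neighborhood of
$\{r_0/2\le r\le2r_0\}$. Our first aim is to extend (\ref{eqn:cone}) along the
whole light cone, with a radius of convergence that does not shrink.

\begin{lem}
\label{lem:distance}
There is $\delta_1>0$ such that, whenever $r(x_0,y_0)\ge r_0/2$, the function $r$
extends holomorphically to the product of the $\delta_1$-balls about $x_0$ and
$y_0$, with first derivatives bounded by $C$.
\end{lem}

\begin{proof}
Use Fermi coordinates along the geodesic from $x_0$ to $y_0$. Divide it by points
$\tau_0<\cdots<\tau_I$ into segments of length between $r_0/4$ and $r_0/2$. Let
$\mathcal{L}(w;x,y)$ be the length of the broken geodesic with vertices $x$,
$(\tau_1,w_1),\ldots,(\tau_{I-1},w_{I-1})$, $y$. Each of its summands extends
holomorphically to a fixed ball, with uniform bounds.

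At $(0;x_0,y_0)$ the gradient $\partial_w\mathcal{L}$ vanishes. The Hessian
$\mathcal{H}$ is bounded and block tridiagonal. It is the index form of the broken
Jacobi field $\mathcal{J}$ with values $w_i$, so that
$$
\mathcal{H}(w,w)\ge\int\left(|\mathcal{J}'|^2+\kappa^2|\mathcal{J}|^2\right)
\ge c\sum_i|w_i|^2.
$$
For small $\epsilon$, the operator $(1-\epsilon\mathcal{H})^l$ has bandwidth $l$
and norm at most $e^{-cl}$. By the Neumann series, the entries of
$\mathcal{H}^{-1}$ decay exponentially off the diagonal. Hence $\mathcal{H}^{-1}$
is bounded on $\ell^\infty$, uniformly in $I$. The implicit function theorem in
$\ell^\infty$ then gives a critical point $w(x,y)$, holomorphic on balls of a
fixed radius.

For real $x$ and $y$, the two unit tangents at each vertex have the same projection
on the slice $\tau=\tau_i$, and point to the same side of it. So the critical path
is a geodesic, and the critical value is $r(x,y)$. Its derivatives in $x$ and $y$
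are those of the first and last summands of $\mathcal{L}$, which are bounded.
\end{proof}

For fixed $x$, let $\mathcal{V}=\mathrm{grad}_y\,r$,
$\theta=\mathrm{div}\,\mathcal{V}$ and $\mathcal{D}=\mathcal{V}+\theta/2$. In polar
coordinates
$$
-\Delta=\mathcal{V}^2+\theta\,\mathcal{V}-\Delta_\perp=\mathcal{D}^2+\mathcal{R},
\qquad\mathcal{R}=-\Delta_\perp-\tfrac12\,\mathcal{V}\theta-\tfrac14\,\theta^2,
$$
where $\Delta_\perp$ is the Laplacian of the spheres $r=\mathrm{const}$. We have
$$
(\partial_t^2+\Delta)\big(u\,\chi(t-r)\big)=2(\mathcal{D}u)\,\chi'(t-r)+(\Delta u)\,\chi(t-r).
$$
The wave equation for (\ref{eqn:cone}) is therefore equivalent to
\begin{equation}
\label{eqn:transport}
\mathcal{D}u_0=0,\qquad\mathcal{D}\left(2u_{j+1}-\mathcal{D}u_j\right)=\mathcal{R}u_j.
\end{equation}
Integrating these equations along the rays from $x$ defines $u_j$ for all
$r\ge r_0/2$.

\begin{lem}
\label{lem:transport}
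There is $\delta_2>0$ such that, whenever $r(x_0,y_0)\ge r_0$, every $u_j$ extends
holomorphically to the product of the $\delta_2$-balls about $x_0$ and $y_0$, and
$|u_j|\le C^{j+1}j!\,e^{Cr(x_0,y_0)}$ there.
\end{lem}

\begin{proof}
Use Fermi coordinates along the ray from $x_0$ through $y_0$. Let $\delta>0$ be
small, and let $x$ lie in the $\delta^2$-ball about $x_0$. By Lemma
\ref{lem:distance}, $r-\tau$ and its derivative in $\tau$ are
$O(|x-x_0|+|w|)$. Hence $(r,w)$ are holomorphic coordinates for $y$ on the sets
$$
\Omega_\sigma=\{\Re r>r_0-\sigma,\ |\Im r|<\sigma,\ |w|<\sigma\},\qquad
\delta/2\le\sigma\le\delta.
$$
In these coordinates $\theta$ and the coefficients of $\mathcal{V}$ and
$\mathcal{R}$ are holomorphic and bounded. The operator $\mathcal{R}$ has order two
and contains only derivatives in $w$.

We have $\mathcal{V}=\partial_r+Z\cdot\partial_w$, with
$Z=\Sigma(\Re r)\,w+O(\delta^2)$ on $\Omega_\delta$. Here $\Sigma(r)$ is the shape
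operator, along the ray, of the sphere of radius $r$ about $x_0$. It is symmetric,
and $\Sigma\ge\kappa$ by Hessian comparison. The backward flow of $\mathcal{V}$ for
time $s\ge0$ sends $(r,w)$ to a point $(r-s,w(s))$. For small $\delta$, we get
$d|w|/ds\le-\kappa\delta/8$ as long as $|w|\ge\delta/4$. Thus
\begin{equation}
\label{eqn:contraction}
|w(s)|\le\max\left(\delta/4,\ |w(0)|-\kappa\delta s/8\right).
\end{equation}
In particular, the trajectory stays in $\Omega_\sigma$ until it reaches
$\Re r=r_0$. There the local bounds in (\ref{eqn:cone}) apply. So
(\ref{eqn:transport}) extends the $u_j$ holomorphically to $\Omega_\delta$, and
holomorphically in $x$.

Let $\lambda_0=1+\sup|\theta|/2$, and define
$\|u\|_\sigma=\sup_{x}\sup_{\Omega_\sigma}e^{-\lambda_0\Re r}|u|$. The first
equation in (\ref{eqn:transport}) gives $\|u_0\|_\delta\le C$. Suppose that
$\delta/2\le\sigma-\epsilon<\sigma\le\delta$. By Cauchy's inequalities,
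$\|\mathcal{D}u_j\|_{\sigma-\epsilon}\le C\epsilon^{-1}\|u_j\|_\sigma$.

To estimate $2u_{j+1}-\mathcal{D}u_j$, we integrate (\ref{eqn:transport}) backward
from a point of $\Omega_{\sigma-\epsilon}$ with $\Re r>r_0$. By
(\ref{eqn:contraction}), the distance from $w(s)$ to the sphere $|w|=\sigma$ is at
least $\min(\delta/4,\epsilon+\kappa\delta s/8)$. We apply Cauchy's inequalities to
$\mathcal{R}u_j$ with this radius. The integrating factor is at most
$e^{(\lambda_0-1)s}$, so the integral has weighted norm at most
$$
C\,\|u_j\|_\sigma\int_0^\infty
\frac{e^{-s}\,ds}{\min(\delta/4,\epsilon+\kappa\delta s/8)^2}
\le\frac C\epsilon\,\|u_j\|_\sigma.
$$
The initial value at $\Re r=r_0$, and the points with $\Re r\le r_0$, are covered by
the local bounds. Altogether,
$$
\|u_{j+1}\|_{\sigma-\epsilon}\le\frac C\epsilon\,\|u_j\|_\sigma+C^{j+2}(j+1)!.
$$
Iterating $l$ times from $\sigma=\delta$, with $\epsilon=\delta/(2l)$, we obtain
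$$
\|u_l\|_{\delta/2}\le\sum_{j\le l}(Cl)^{l-j}\,C^{j+1}j!\le C^{l+1}\,l!.
$$
The $\delta^2$-ball about $y_0$ lies in $\Omega_{\delta/2}$, so we may take
$\delta_2=\delta^2$.
\end{proof}

\begin{lem}
\label{lem:tail}
There is $\delta_3>0$ such that (\ref{eqn:cone}) holds whenever $r\ge r_0$ and
$t-r<\delta_3$. Furthermore, for every $\epsilon>0$ there is $C$ such that, for all
$l\ge0$,
\begin{equation}
\label{eqn:tail}
\left|\partial_t^lK(t,x,y)\right|\le C^{l+1}\,l!\,e^{Ct}\qquad
\mbox{if }t\ge r(x,y)+\epsilon.
\end{equation}
\end{lem}

\begin{proof}
Fix $x$, and extend $K$ by zero to $t\le0$. By Lemma \ref{lem:transport}, the series
in (\ref{eqn:cone}) converges for $r>r_0/2$ and $t-r<\delta_3$, if $\delta_3$ is
small. It solves the wave equation there. Its difference with $K$ vanishes for
$r<2r_0$, so it extends by zero to a solution on the open set $\{t-r<\delta_3\}$.
This solution vanishes for $t<r_0$, and the set contains the backward light cone of
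each of its points. By finite propagation speed the difference is zero.

Consider now the layer $\epsilon\le t-r\le\delta_3/2$. By (\ref{eqn:hadamard}) for
$r\le r_0$, and by (\ref{eqn:cone}) for $r\ge r_0$, the function $K$ extends
holomorphically in $(t,y)$ to balls of a fixed radius about its points, with bound
$Ce^{Ct}$. This gives (\ref{eqn:tail}) in the layer.

Choose a smooth function $\psi(t,y)$, with uniformly bounded derivatives, equal to
$0$ for $t-r\le\delta_3/4$ and to $1$ for $t-r\ge\delta_3/2$. Then
$v=\psi\,\partial_t^lK$ vanishes for $t\le0$, and solves
$$
(\partial_t^2+\Delta)v=F,\qquad F=[\partial_t^2+\Delta,\psi]\,\partial_t^lK.
$$
The function $F(t,\cdot)$ is supported in the layer, and in a metric ball of volume
at most $Ce^{Ct}$. Hence $\|(1+\Delta)^nF(t,\cdot)\|_{L^2}\le C^{l+1}l!\,e^{Ct}$. We
have $\|\sin(s\sqrt\Delta)/\sqrt\Delta\|\le s$ on $L^2$. Duhamel's formula and the
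Sobolev embedding therefore give $|v|\le C^{l+1}l!\,e^{Ct}$, which proves
(\ref{eqn:tail}) for $t-r\ge\delta_3/2$.
\end{proof}

The claims on $w_1$ follow by integrating (\ref{eqn:tail}) with $y=x$.

Now fix $\gamma\neq1$, and write $\ell=\ell_\gamma$. The quotient
$Z_\gamma\backslash\widetilde N$ is swept out by the unit speed geodesics $x(s)$,
$s\ge0$, that leave the axis of $\gamma$ orthogonally. They are parametrized by a
foot point, in an interval of length at most $\ell$, and by a direction in
$S^{n-2}$. The volume element in $s$ is $s^{n-2}\mathcal{I}(s)\,ds$. Let
$f(s)=r\big(x(s),\gamma x(s)\big)$.

By the Jacobi equation and Lemmas \ref{lem:distance} and \ref{lem:transport}, the
functions $\mathcal{I}$, $f$ and $u_j\big(x(s),\gamma x(s)\big)$ are holomorphic in a
strip of fixed width about the real axis. There $f'$ is bounded and
$|\mathcal{I}|\le Ce^{C|s|}$. On the real axis $f$ is convex, with $f(0)=\ell$ and
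$f'(0)=0$. Since $\ell\ge r_0$, the index form gives $f''(0)\ge c$ as in Lemma
\ref{lem:distance}. It follows that
\begin{equation}
\label{eqn:convex}
f'(s)\ge c\,\min(s,1)\qquad(s\ge0).
\end{equation}
As $K$ is supported in $r\le t$, we have $w_\gamma=0$ for $t<\ell$. Also, the
integral defining $w_\gamma(t)$ extends only over $s\le C(1+t)$, a set of volume at
most $Ce^{Ct}$.

Suppose first that $t-\ell$ is small, so that (\ref{eqn:cone}) applies. The
substitution $f(s)=\ell+u^2/2$ is biholomorphic on a disc of fixed radius. Reversing
the direction of $x(s)$ changes $u$ into $-u$. After integration over foot points and
directions, the coefficient of $\chi_+^{j-p}(t-\ell-u^2/2)$ is therefore
$$
u^{n-2}\sum_{i\ge0}B_{ij}\,u^{2i}\,du,\qquad|B_{ij}|\le C^{i+j+1}j!\,e^{C\ell}.
$$
With $v=u^2/2$ we have $u^{n-2+2i}\,du=2^{p+i-1}\Gamma(p+i)\,\chi_+^{p+i-1}(v)\,dv$.
The convolution rule then gives
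$$
w_\gamma(t)=\sum_{i,j\ge0}2^{p+i-1}\,\Gamma(p+i)\,B_{ij}\,\frac{(t-\ell)_+^{i+j}}{(i+j)!}.
$$
Since $i!\,j!\le(i+j)!$, there is $\delta_4>0$, independent of $\gamma$, such that
$w_\gamma$ agrees on $[\ell,\ell+\delta_4)$ with a holomorphic function on
$|t-\ell|<\delta_4$, bounded by $Ce^{C\ell}$.

Suppose next that $t_0\ge\ell+\delta_4/2$. Let $\epsilon<\delta_4/4$ be a small
constant, put $t_1=t_0-\epsilon$, and consider $|t-t_0|<\epsilon/2$. We split the
integral defining $w_\gamma$ according to whether $f<t_1$ or $f\ge t_1$. In the first
part (\ref{eqn:tail}) applies. So this part extends holomorphically to a disc of fixed
radius about $t_0$, with bound $Ce^{Ct_0}$.

In the second part (\ref{eqn:cone}) applies. By (\ref{eqn:convex}), $f$ has a
holomorphic inverse, with bounded derivative, on a disc about $t_1$ whose radius is
independent of $\gamma$, $t_0$ and $\epsilon$. In the variable $v=f(s)$, the
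coefficient of $\chi_+^{j-p}(t-v)$ is then $\sum_iB'_{ij}(v-t_1)^i\,dv$, where
$|B'_{ij}|\le C^{i+j+1}j!\,e^{Ct_0}$ and $C$ does not depend on $\epsilon$. Hence this
part equals
$$
\sum_{i,j\ge0}B'_{ij}\,i!\,\chi_+^{i+j+1-p}(t-t_1).
$$
If $\epsilon$ is small enough, the series converges for complex $t$ with
$|t-t_0|<\epsilon/2$, and is bounded by $Ce^{Ct_0}$. These local extensions agree on
the real axis, so they fit together. This proves statement 1.

Finally, we integrate by parts $L$ times:
\begin{eqnarray*}
\int_\ell^\infty e^{-i\lambda t}\chi W_\gamma\,dt&=&
e^{-i\lambda\ell}\sum_{l<L}\frac{(\chi W_\gamma)^{(l)}(\ell)}{(i\lambda)^{l+1}}\\
&&+\frac1{(i\lambda)^L}\int_\ell^Te^{-i\lambda t}\,(\chi W_\gamma)^{(L)}\,dt.
\end{eqnarray*}
By statement 1, Cauchy's inequalities and the Leibniz rule,
$$
\left|(\chi W_\gamma)^{(L)}\right|\le Ce^{CT}\sum_{l\le L}\binom Ll\,L^{L-l}\,l!\,\delta^{-l}
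\le Ce^{CT}\big(L\,(1+1/\delta)\big)^L.
$$
With $\eta=e^{-1}(1+1/\delta)^{-1}$, the remainder is $O(e^{CT-\eta\lambda})$. The same
estimate applies to $w_1$, for which there are no boundary terms. Only the classes with
$\ell_\gamma<T$ contribute, and by volume growth there are at most $Ce^{CT}$ of them.
Summing in (\ref{eqn:classes}) gives statement 2, and ends the proof.

\end{document}
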